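# The Exact Cost of Subquadratic Memory in High-Dimensional Quantile Regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the smallest estimation error attainable in a linear quantile regression model with $p$ covariates by procedures that cannot store a $p\times p$ matrix. The covariates are Gaussian, the errors and the coefficients are i.i.d. with smooth densities, and the sample size is proportional to $p$. For every fixed number of passes over the data, we give a sharp lower bound on the Bayes risk of all procedures with $o(p^2)$ bits of memory. The bound is an explicit constant, obtained from a scalar delay equation, and a message passing estimator with nearly linear memory attains it. We prove the corresponding result for divide-and-conquer procedures that communicate $o(p^2)$ bits. No restriction is placed on computation or on what the memory contains. It follows that subquadratic memory always loses efficiency in this regime, and that in some models the loss stays large however many passes are allowed.

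## 1. Introduction

Many data sets are larger than the memory of the device that analyzes them. They are read from disk in batches, held by the nodes of a sensor network, or observed once in a stream. A basic statistical question is how much accuracy is lost as a result. We study it in the linear quantile regression (QR) model
$$Y_i=X_i'\beta+\epsilon_i,\qquad \mathbb P(\epsilon_i\le0\mid X_i)=\tau,\qquad i=1,\dots,n,\tag{1}$$
where $\beta\in\mathbb R^p$.

Chen, Liu and Zhang (2019) showed that nothing need be lost in moderate dimension. Their estimator sweeps through the batches a few times and is as efficient as the pooled QR estimator when, roughly, $p=o(n^{1/3})$. It carries a $p\times p$ matrix from one batch to the next. For large $p$ this matrix is itself too large to store, which raises the following question.

> **What is the smallest error that any procedure can attain in $q$ passes over the data, if its memory cannot hold a $p\times p$ matrix?**

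An answer should meet two requirements.

1. It should cover every procedure that respects the memory constraint, including procedures that encode the data in arbitrary ways.
2. It should identify the error exactly. Efficiency is a statement about constants, so a rate does not settle it.

Existing memory lower bounds meet the first requirement, and exact analyses of particular algorithms meet the second. This paper meets both, in the usual setting for exact high-dimensional asymptotics. The covariates are isotropic Gaussian, the coefficients are i.i.d. with density $\pi$, the errors are i.i.d. with density $f$, and $n/p\to\alpha$.

Let $\operatorname{mmse}(\gamma)$ be the smallest mean squared error for estimating $B\sim\pi$ from $\gamma B+\sqrt\gamma Z$, where $Z\sim N(0,1)$. Let $I(v)$ be the Fisher information for location of $f*N(0,v)$. Put $\Phi(\gamma)=I(\operatorname{mmse}(\gamma))$, and let $\gamma(\cdot)$ solve
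$$\gamma(t)=\alpha\int_{(t-1)_+}^{t}\Phi(\gamma(s))\,ds,\qquad t\ge0.\tag{2}$$
Our main result (Theorem 4.4) is that the optimal risk with $q$ passes and $S$ bits of memory converges to
$$\operatorname{mmse}(\gamma(q))\qquad\text{whenever } p\log p\ll S\ll p^2 .$$
For $q$ rounds of parallel aggregation, (2) is replaced by the recursion $\gamma_{t+1}=\alpha\Phi(\gamma_t)$ (Theorem 4.5). We highlight three consequences.

1. Increasing the memory from nearly linear to nearly quadratic does not reduce the limiting risk at all.
2. Every additional pass strictly reduces it. Hence no fixed number of passes matches the unconstrained Bayes estimator.
3. As $q$ grows, the risk decreases to that of approximate message passing (AMP), which can be far above the unconstrained risk. Such gaps are widely conjectured to hold for polynomial-time algorithms. Here they are proved, without complexity assumptions, for subquadratic memory and any fixed number of passes.

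The contribution is the lower bound. We record the memory states at a few times and add some summary statistics to the record. The log-likelihood of this enlarged record turns out to have a Hessian close to a multiple of the identity, whatever the procedure has stored. Two integrations by parts then give both the estimation error and the growth of that multiple.

### 1.1. Organization and notations

Section 2 reviews related work. Section 3 defines the procedures, the optimal estimator and the enlarged record. Section 4 states the results, Section 5 gives two examples, and Section 6 concludes. The proofs are in the appendices.

We write $\|\cdot\|$ for the Euclidean or spectral norm, $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_*$ for the nuclear norm. Scalar functions act on vectors coordinatewise. KL and MI denote relative entropy and mutual information. We put $\psi=-f'/f$ and $I_0=I(0)$. Constants $C$ may depend on $\alpha,q,\pi,f$ and on fixed test functions.

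## 2. Related works

Memory-constrained and distributed QR has been studied by Chen, Liu and Zhang (2019), Volgushev, Chao and Cheng (2019) and Tan, Battey and Zhou (2022), among others. These papers construct estimators that match the pooled fit when the number of effective parameters is small relative to $n$.

General memory lower bounds for learning and regression include Steinhardt and Duchi (2015), Raz (2017), Dagan, Kur and Shamir (2019) and Sharan, Sidford and Valiant (2019). OpenAI (2026) shows that order $p\log(1/\varepsilon)$ samples are needed for accuracy $\varepsilon$ in noiseless Gaussian regression with $O(p^2)$ bits. Dudeja and Hsu (2024) and Garg et al. (2026) treat multi-pass problems with planted structure, and Wu, Wang and Deng (2026) treat mean estimation. These results determine orders of magnitude. We do not know of an earlier result that identifies the exact limiting risk over all subquadratic-memory regression procedures.

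The closest work is Celentano, Montanari and Wu (2020), extended by Montanari and Wu (2024). They prove that Bayes AMP is optimal among first-order methods, which alternate a fixed number of matrix–vector products with Lipschitz maps. They allow more general priors and links than we do. The recursion in Theorem 4.5 is theirs. What is new is its validity for arbitrary messages of nearly quadratic total length. The unconstrained Bayes risk was determined by Reeves and Pfister (2019) and Barbier et al. (2019).

Our estimator is a sequential form of generalized AMP (Rangan, 2011), and we claim no novelty for its design. One-pass learning curves for optimized online rules go back to Kinouchi and Caticha (1992) and Opper (1996). Manoel et al. (2017) analyze one-pass mini-batch AMP.

The lower bound uses several known devices:

- The score of a message is a conditional expectation of the data score, as in Barnes, Han and Özgür (2020).
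- Weak side information removes posterior correlations (Montanari, 2008).
- The use of many posterior draws is related to the high-moment method of Raz (2017).
- Gaussian limits for cavity fields can be obtained by Stein's method (Chatterjee, 2010).

## 3. Methodology

### 3.1. Sequential and parallel procedures

The sample is divided into $N=n/m$ batches of size $m$. The case $m=1$ is an ordinary data stream.

A *sequential procedure* reads the batches in order, $q$ times. It keeps a state in $\{0,1\}^S$. On reading a batch, it replaces the state by any measurable function of the state, the batch and the time. Its output is a function of the final state.

A *parallel procedure* has $q$ rounds. In each round, the holder of each batch sends a message of prescribed length, computed from its batch and all messages of earlier rounds. The lengths in one round total at most $S$ bits. The output is a function of all the messages.

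Procedures may be randomized, may know $\pi$ and $f$, and have unlimited computing power. Let $R_q^{\rm seq}$ and $R_q^{\rm par}$ be the infima of $p^{-1}\mathbb E\|\hat\beta-\beta\|^2$ over the two classes.

### 3.2. A smoothed-score estimator

Let $\eta_\gamma(h)=\mathbb E[B\mid\gamma B+\sqrt\gamma Z=h]$, with $\eta_0\equiv\mathbb EB$. Let $\psi_v=-\{\log(f*N(0,v))\}'$.

**Algorithm 1.** Divide the sample into $K$ consecutive groups of nearly equal size. Initialize $\xi=0\in\mathbb R^n$, and $U_g=0\in\mathbb R^p$, $c_g=0$ for $g\le K$. In each of $q$ passes, for $g=1,\dots,K$:

1. Set $\gamma=\sum_kc_k$, $v=\operatorname{mmse}(\gamma)$ and $\hat\beta=\eta_\gamma(\sum_kU_k)$.
2. For each $i$ in group $g$, replace $\xi_i$ by $\psi_v(Y_i-X_i'\hat\beta+v\xi_i)$.
3. Set $c_g=\alpha I(v)/K$ and $U_g=\sum_{i\in g}X_i\xi_i+c_g\hat\beta$.

Finally, repeat step 1 and output $\hat\beta$.

The algorithm stores $O(Kp)$ numbers, and for $K=1$ it is a parallel procedure. As in Chen, Liu and Zhang (2019), the score is smoothed with a bandwidth, here $\sqrt v$, that tracks the current error.

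### 3.3. Annotated transcripts

The following construction is used only for the lower bound. Fix a deterministic procedure, integers $K$ and $M$, and a function $\phi\in C_c^\infty$ approximating $\psi$.

After appending at most $KM$ batches that the procedure ignores, divide the sample into $K$ consecutive *groups* of size $n_0$. Divide each group into $M$ *blocks* of size $b$, each a union of consecutive batches. Write $\mathbf X_r$ and $\epsilon_r$ for the design matrix and error vector of block $r$. The *message* of a block is the state at the end of the block in the sequential case. In the parallel case it is the collection of messages of its batches.

A *stage* is one reading of one group, in one pass or round. The *transcript* lists all messages together with the annotations defined below. Each stage has a reference transcript $\Pi^-$. In the sequential case it runs up to and including the messages of that stage. In the parallel case it consists of all earlier rounds.

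At the end of a stage, each block $r$ in the group does the following.

1. It privately receives $\sqrt s\,\phi(\epsilon_r)+Z$, with a fresh $Z\sim N(0,\mathrm{Id}_b)$ and a small deterministic $s$. Let $D_r$ consist of its samples and all such vectors received so far.
2. It computes $\bar\phi_r=\mathbb E[\phi(\epsilon_r)\mid D_r,\Pi^-]$.
3. It appends the *annotation* $(T_r,\kappa_r)$. Here $\kappa_r=\lfloor\|\bar\phi_r\|^2\rfloor/p$, and $T_r$ is $\mathbf X_r'\bar\phi_r$ rounded to $p^{-1}\mathbb Z^p$. If $\|\mathbf X_r\|>3$, set $T_r=0$.

The original procedure ignores the annotations.

For a given stage, let $\mathcal F$ be generated by $\Pi^-$ and the $D_r$ of all blocks in the group. Let $L(\beta)$ be the likelihood of these observations. Let $\mathbf X$, $\epsilon$ and $\bar\phi$ be the stacked quantities for the group. Define
$$\hat\gamma=\sum_{r\text{ outside the group}}\kappa_r,\qquad \bar\kappa=\|\bar\phi\|^2/n_0,$$
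using the latest $\kappa_r$ in $\Pi^-$, or zero for an unread block. Both are $\mathcal F$-measurable.

## 4. Theoretical results

### 4.1. Asymptotics for sequential procedures

We assume model (1) and the following conditions.

**(C1)** The variables $X_i\sim N(0,\mathrm{Id}_p/p)$, $\beta_j\sim\pi$ and $\epsilon_i\sim f$ are all independent, and $n/p\to\alpha\in(0,\infty)$.

**(C2)** Each $g\in\{\pi,f\}$ is a positive $C^2$ density with a finite fourth moment. The function $(\log g)''$ is bounded, and $(\log g)'(x)+a_gx$ is bounded for some $a_g\ge0$.

**(C3)** The number $q$ is fixed, $m=o(p)$ and $S=o(p^2)$.

Under (C1), the risk is the mean squared error of the fitted conditional quantile at a new covariate. Condition (C2) covers logistic densities, Student densities with more than four degrees of freedom, and Gaussian location mixtures with finitely many components. Neither symmetry nor log-concavity is required.

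Three propositions lead to the lower bound. They hold under (C1)–(C3), uniformly over stages. The first describes the curvature of the likelihood.

**Proposition 4.1.** *The parameters of Section 3.3 can be chosen, depending on $p$, so that $K\to\infty$, $n_0/K\to\infty$, $Kn_0/p\to\alpha$, $|\phi|\le|\psi|+1$, $\phi\to\psi$ in $L^2(f)$, and*
$$\nabla^2\log L(\beta)=-\hat\gamma\,\mathrm{Id}-\mathbf X'\operatorname{diag}(\psi'(\epsilon))\mathbf X+\Delta,$$
*where*
$$\mathbb E\|\Delta\|_*\le pK^{-4},\qquad \max_j\mathbb E|\Delta_{jj}|^3\le C.$$
*Moreover, $\mathbb E|\langle\bar\phi,\phi(\epsilon)-\bar\phi\rangle|=o(n_0)$.*

We use these parameters from now on. The next proposition says that each coefficient is effectively observed in Gaussian noise, with signal-to-noise ratio $\hat\gamma$.

**Proposition 4.2.** *Let $h=\nabla\log L(\beta)+\hat\gamma\beta$. For every bounded continuous $g$,*
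$$\frac1p\sum_jg(\beta_j,h_j,\hat\gamma)-\bar g(\hat\gamma)\to0\quad\text{in probability},$$
*where $\bar g(\gamma)=\mathbb E\,g(B,\gamma B+\sqrt\gamma Z,\gamma)$. Every $\mathcal F$-measurable estimator satisfies*
$$p^{-1}\mathbb E\|\hat\beta-\beta\|^2\ge\mathbb E\operatorname{mmse}(\hat\gamma)-o(1).$$

The third limits what the current group contributes to later values of $\hat\gamma$.

**Proposition 4.3.** $\mathbb E\{\bar\kappa-\Phi(\hat\gamma)\}_+=o(1)$.

Iterating Proposition 4.3 and then applying Proposition 4.2 gives the lower bound in our main result.

**Theorem 4.4.** *Assume (C1)–(C3), and let $\gamma(\cdot)$ solve (2). Then*
$$\liminf_{p\to\infty}R_q^{\rm seq}\ge\operatorname{mmse}(\gamma(q)).$$
*If also $S/(p\log p)\to\infty$, then $R_q^{\rm seq}\to\operatorname{mmse}(\gamma(q))$. Algorithm 1 attains this limit when $K\to\infty$ slowly enough.*

**Remark (Loss of efficiency).** The function $\gamma(t)$ increases strictly to the smallest root $\gamma_\infty$ of $\gamma=\alpha\Phi(\gamma)$; see Appendix A.1. An unconstrained estimator can imitate $q+1$ passes. Its limiting risk is therefore strictly smaller than that of every $q$-pass procedure with $o(p^2)$ bits.

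**Remark (The memory condition).** The condition $S=o(p^2)$ cannot be weakened to $S=O(p^2)$. For fixed $\delta$, the design rounded to the grid $\delta p^{-1/2}\mathbb Z$ fits in $O(p^2)$ bits with high probability. The rounding errors are independent, centered and bounded, so they have spectral norm $O(\delta)$. One pass can thus store the data and then run $q+1$ passes of Algorithm 1 internally. Its steps are Lipschitz, so this beats the bound for large $K$ and small $\delta$.

### 4.2. Asymptotics for parallel procedures

**Theorem 4.5.** *Assume (C1)–(C3). Let $\gamma_0=0$ and $\gamma_{t+1}=\alpha\Phi(\gamma_t)$. Then*
$$\liminf_{p\to\infty}R_q^{\rm par}\ge\operatorname{mmse}(\gamma_q).$$
*If also $S/(Np\log p)\to\infty$, then $R_q^{\rm par}\to\operatorname{mmse}(\gamma_q)$. Algorithm 1 with $K=1$ attains this limit.*

Thus, when $\log p\ll m\ll p$, sending one vector per machine per round is optimal among all protocols with subquadratic total communication.

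## 5. Examples

### 5.1. The sample cost of one pass

Let $\pi=N(0,\rho)$ and $f=N(0,\sigma^2)$, so that $\tau=1/2$. Then $\operatorname{mmse}(\gamma)=(\rho^{-1}+\gamma)^{-1}$ and $I(v)=(\sigma^2+v)^{-1}$. Integrating (2) over $[0,1]$ shows that the optimal one-pass risk equals $v$ when
$$\alpha=\sigma^2(v^{-1}-\rho^{-1})+\log(\rho/v).$$
The unconstrained Bayes estimator is ridge regression. By the Marchenko–Pastur equation, its risk equals $v$ when
$$\alpha=\sigma^2(v^{-1}-\rho^{-1})+1-v/\rho.$$
The memory constraint therefore costs
$$p\,\{\log(\rho/v)-1+v/\rho+o(1)\}$$
additional samples, whatever the noise level. Reducing the prior risk a hundredfold costs about $3.6p$ additional samples.

### 5.2. A gap that more passes do not close

Let $\pi=\frac12N(-1,\sigma^2)+\frac12N(1,\sigma^2)$, $f=N(0,\sigma^2)$ and $\alpha=1/5$. Each coefficient is a random sign plus a Gaussian term. Revealing the Gaussian term and using (F2) below gives $\operatorname{mmse}(\gamma)\ge1-\gamma$. Since $I(v)\le1/v$, we have $\alpha\Phi(1/2)\le2/5$, so $\gamma_\infty<1/2$. Every procedure satisfying (C3) therefore has limiting risk at least $1/2$, for every $q$ and $\sigma$.

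Without the constraint, the limiting risk is $O(\sigma^2)$. To see this, let $a$ be the true sign vector, let $\mathbf X$ be the full design, and let $\hat a$ minimize $\|Y-\mathbf Xa^*\|$ over $a^*\in\{\pm1\}^p$. With probability tending to one, $\|Y-\mathbf Xa\|^2\le3n\sigma^2$, and hence $\|\mathbf X(\hat a-a)\|^2\le12n\sigma^2$. A fixed $a^*$ with $\|a^*-a\|^2\ge\delta p$ satisfies the last inequality with probability at most $(12e\sigma^2/\delta)^{n/2}$. A union bound excludes all such $a^*$ when $\delta$ is a large enough multiple of $\sigma^2$.

## 6. Conclusions and future works

When $n$ is proportional to $p$, the cost of subquadratic memory has an exact description. It depends on the number of passes, but not on where the memory lies between $p\log p$ and $p^2$.

The theorems are limited to isotropic Gaussian designs, errors independent of the covariates, smooth priors and fixed $q$. The lower bounds remain minimax lower bounds for larger QR models, but need not be sharp there. It would be useful to treat heteroscedastic errors and exactly sparse priors. The most interesting remaining question is whether the gap in Section 5.2 persists for polynomially many passes. Our argument does not establish this.

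## Appendix A. Proof of technical results

### A.1. Preliminaries

We use two published facts.

**(F1)** (Talagrand, 1996.) A vector $V$ with law $\mu$ can be coupled with a standard Gaussian vector $G$ so that $\mathbb E\|V-G\|^2\le2\,\mathrm{KL}(\mu\,\|\,N(0,\mathrm{Id}))$.

**(F2)** (Payaró and Palomar, 2009.) Let $V$ have a finite fourth moment, and let $Z$ be standard Gaussian and independent of $V$ and of a $\sigma$-field $\mathcal G$. If $\Sigma_s=\operatorname{Cov}(V\mid\mathcal G,\sqrt sV+Z)$, then $\frac d{ds}\mathbb E\operatorname{tr}\Sigma_s=-\mathbb E\|\Sigma_s\|_F^2$.

*The delay equation.* By (F2), the positive function $\operatorname{mmse}$ is Lipschitz and strictly decreasing. Let $\operatorname{mmse}_f$ be the same function with $f$ in place of $\pi$. Tweedie's formula gives $I(v)=v^{-1}-v^{-2}\operatorname{mmse}_f(1/v)$, so $I$ is locally Lipschitz on $(0,\infty)$. Stam's inequality $1/I(v+w)\ge1/I(v)+w$ shows that $I$ is strictly decreasing. Thus $\Phi$ is locally Lipschitz and strictly increasing, with values in $(0,I_0]$.

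Solving on successive unit intervals shows that (2) has a unique solution. Its derivative is $\alpha\Phi(\gamma(t))$ for $t<1$ and $\alpha\{\Phi(\gamma(t))-\Phi(\gamma(t-1))\}$ for $t>1$. The latter cannot have a first zero, so $\gamma$ is strictly increasing. Hence $\gamma(t)<\alpha\Phi(\gamma(t))$ for all $t$, and the limit of $\gamma(t)$ is the smallest root $\gamma_\infty$.

*The likelihood of a transcript.* Each entry of a transcript $\Pi$ is a function of earlier entries and of the data of one block. The data consistent with $\Pi$ therefore form a product set $\prod_rA_r$. Given $\beta$, the blocks are independent; write $P_\beta$ for the law of a block. Then
$$\mathbb P(\Pi\mid\beta)=\prod_rW_r(\beta),\qquad W_r(\beta)=P_\beta(A_r).$$
Given $(\Pi,\beta)$, the blocks are still independent, with laws $P_\beta(\cdot\mid A_r)$. The set $A_r$ changes only when block $r$ adds an entry.

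Consider the log-likelihood of sample $i$, including its private observations, as a function of $X_i'\beta$. Its first derivative and its negative second derivative are
$$\psi_i^+=\psi(\epsilon_i)-\sum\sqrt sZ_i\phi'(\epsilon_i),\qquad
\omega_i=\psi'(\epsilon_i)+\sum\{s\phi'(\epsilon_i)^2-\sqrt sZ_i\phi''(\epsilon_i)\},$$
where the sums run over the private observations received so far. Differentiating under the integral,
$$\begin{aligned}
\nabla\log W_r&=\mathbb E[\mathbf X_r'\psi_r^+\mid\Pi,\beta],\\
\nabla^2\log W_r&=\operatorname{Cov}(\mathbf X_r'\psi_r^+\mid\Pi,\beta)-\mathbb E[\mathbf X_r'\operatorname{diag}(\omega_r)\mathbf X_r\mid\Pi,\beta].
\end{aligned}\tag{3}$$
Dominated convergence applies locally in $\beta$, because (C2) makes $\psi$ Lipschitz and $\psi(\epsilon_i)$ sub-Gaussian. Note that $\mathbb E\psi'(\epsilon_i)=I_0$.

### A.2. Proof of Proposition 4.1

Fix $K$ and $\delta\in(0,1)$, and make the following choices.

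- Take $\phi\in C_c^\infty$ with $|\phi|\le|\psi|+1$ and $\|\phi-\psi\|_{L^2(f)}\le\delta$. Let $Q\ge1$ bound $|\phi|$, $|\phi'|$ and $|\phi''|$.
- Take $M$ so large that $(b/p)Q^2\log(8Q/\delta)\le\delta$ for large $p$.
- Put $s_0=\delta^2/Q^4$. By (F2), the strengths $s\le s_0$ can be chosen in chronological order so that, at every annotation,
$$\mathbb E\|\Sigma\|_F^2\le Q^2b/s_0,\qquad \Sigma=\operatorname{Cov}(\phi(\epsilon_r)\mid D_r,\Pi^-).\tag{4}$$

Each fixed $L^k$ norm of $\psi_i^+-\psi(\epsilon_i)$ and of $\omega_i-\psi'(\epsilon_i)$ is then $O(\delta)$. Until the last paragraph of this subsection, $o(\cdot)$ refers to $p\to\infty$ with $K$ and $\delta$ fixed, and $C$ depends on neither. In particular, $b$ is proportional to $p$, and the whole transcript has entropy $o(p^2)$.

**Lemma A.1.** *Let $\Pi$ be $\Pi^-$ extended by the entries of block $r$, up to and including its annotation. Put $\sigma^2=(bI_0/p-\kappa_r)_+$. There is a coupling with $G\sim N(0,\mathrm{Id}_p)$, independent of $(\Pi,\beta)$, such that*
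$$\mathbb E\|\mathbf X_r'\psi_r^+-T_r-\sigma G\|^2\le C\delta b+o(b).$$

*Proof.* We drop the index $r$.

*Step 1: a block carries $O(b)$ information about $\beta$.* Let $P_0$ be the law of $D$ when the coefficient vector is zero. Using $P_0(\cdot\mid A)$ as a reference law,
$$\mathrm{MI}(\beta;D\mid\Pi)\le\mathbb E\,\mathrm{KL}(P_\beta\|P_0)-\mathbb E\log\frac{P_\beta(A)}{P_0(A)}.$$
The subtracted term is nonnegative. It is the mean relative entropy between the law of $\Pi$ given $\beta$ and its law when this block alone is drawn from $P_0$. Since $(\log f)''$ is bounded and $sQ^2\le1$, we obtain $\mathrm{MI}(\beta;D\mid\Pi)\le Cb$.

*Step 2: posterior draws give nearly orthogonal residuals.* Put $\ell=\lfloor\delta^2s_0b/Q^2\rfloor$. Given $(D,\Pi)$, draw $\beta^1,\dots,\beta^\ell$ independently from the conditional law of $\beta$. Each $(\beta^j,D,\Pi)$ has the law of $(\beta,D,\Pi)$.

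Because $\Pi$ is a function of $(D,\Pi^-)$, the vectors
$$\zeta^j=\phi(Y-\mathbf X\beta^j)-\bar\phi$$
are conditionally i.i.d. and centered, with covariance $\Sigma$. Round them to $\tilde\zeta^j\in\delta\mathbb Z^b$, and let $\mathcal O=(\Pi,(\beta^j,\tilde\zeta^j)_{j\le\ell})$. Conditional independence gives $\mathrm{MI}(D;\beta^1,\dots,\beta^\ell\mid\Pi)\le\ell\,\mathrm{MI}(D;\beta\mid\Pi)$. Each $\tilde\zeta^j$ has entropy at most $b\log(8Q/\delta)$. Thus
$$\mathrm{MI}(\mathbf X;\mathcal O)\le o(p^2)+C\ell b\log(8Q/\delta).\tag{5}$$

Apply Gram–Schmidt to write $\tilde\zeta^j=\rho_je_j+P_j\tilde\zeta^j$. Here $P_j$ projects onto the span of $e_1,\dots,e_{j-1}$, and $0\le\rho_j\le3Q\sqrt b$. If $\rho_j=0$, choose the next orthonormal vector by a fixed rule. By (4),
$$\mathbb E\|P_j\zeta^j\|^2=\mathbb E\operatorname{tr}(P_j\Sigma)\le\sqrt\ell\,\mathbb E\|\Sigma\|_F\le\delta b.$$
Hence
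$$\mathbb E\|\zeta^j-\rho_je_j\|^2\le C\delta b.\tag{6}$$

*Step 3: the design is nearly Gaussian along one residual.* For fixed orthonormal $e_j$, the vectors $\sqrt p\,\mathbf X'e_j$ are independent standard Gaussian vectors. Our $e_j$ are $\mathcal O$-measurable. Data processing and superadditivity of relative entropy with respect to a product law give
$$\sum_j\mathbb E\,\mathrm{KL}\big(\operatorname{law}(\sqrt p\,\mathbf X'e_j\mid\mathcal O)\,\big\|\,N(0,\mathrm{Id})\big)\le\mathrm{MI}(\mathbf X;\mathcal O).$$
Since $\ell$ is proportional to $p$, (5) and (F1) yield an index $j$ and a standard Gaussian $G$, independent of $\mathcal O$, with
$$\mathbb E\|\mathbf X'e_j-G/\sqrt p\|^2\le C\delta/Q^2+o(1).\tag{7}$$

*Step 4: the annotation determines the length of the residual.* Let $\zeta=\phi(\epsilon)-\bar\phi$. By (4),
$$\mathbb E\langle\bar\phi,\zeta\rangle^2\le Q^2b\,\mathbb E\|\Sigma\|_F=o(b^2).\tag{8}$$
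Since $\|\zeta\|^2=\|\phi(\epsilon)\|^2-\|\bar\phi\|^2-2\langle\bar\phi,\zeta\rangle$, the law of large numbers gives
$$\mathbb E\big|\|\zeta\|^2-(bI_0-p\kappa)\big|\le C\delta b+o(b).\tag{9}$$
Using (6) and $(x-y)^2\le|x^2-y^2|$ for $x,y\ge0$, we get $\mathbb E(\rho_j-\sigma\sqrt p)^2\le C\delta b+o(b)$.

Finally,
$$\begin{aligned}
\mathbf X'\phi(Y-\mathbf X\beta^j)-T-\sigma G
={}&(\mathbf X'\bar\phi-T)+\mathbf X'(\zeta^j-\rho_je_j)\\
&+\rho_j(\mathbf X'e_j-G/\sqrt p)+(\rho_j/\sqrt p-\sigma)G.
\end{aligned}$$
Each term has mean square at most $C\delta b+o(b)$. Here the event $\|\mathbf X\|>3$ contributes $o(1)$, because its probability is exponentially small. Now identify $\beta^j$ with $\beta$. Replacing $\phi(\epsilon)$ by $\psi^+$ adds a term of mean square at most $C\delta^2b$. ∎

We next evaluate the two terms of the Hessian in (3). For random vectors $U$ and $V$, we have $\|\operatorname{Cov}(U,V)\|_*^2\le\mathbb E\|U\|^2\,\mathbb E\|V\|^2$. Since $p\sigma^2\le bI_0$, Lemma A.1 gives
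$$\mathbb E\|\operatorname{Cov}(\mathbf X_r'\psi_r^+\mid\Pi,\beta)-\sigma^2\mathrm{Id}\|_*\le C\sqrt\delta\,b+o(b).$$
By (9), the same bound holds with $bI_0/p-\kappa_r$ in place of $\sigma^2$.

In the second term, replacing $\operatorname{diag}(\omega_r)$ by $\Omega=\operatorname{diag}(\psi'(\epsilon_r))$ costs at most $C\delta b$ in expected nuclear norm. The matrix $\mathbf X_r$ is independent of $(\beta,\epsilon_r)$, so $\mathrm{MI}(\mathbf X_r;\Pi,\beta,\epsilon_r)=o(p^2)$. By (F1), there is a copy $\tilde{\mathbf X}$ of $\mathbf X_r$, independent of $(\Pi,\beta,\epsilon_r)$, with $\mathbb E\|\mathbf X_r-\tilde{\mathbf X}\|_F^2=o(b)$. As $\Omega$ is bounded,
$$\mathbb E\|\mathbf X_r'\Omega\mathbf X_r-\tilde{\mathbf X}'\Omega\tilde{\mathbf X}\|_*=o(b).$$
Also $\mathbb E[\tilde{\mathbf X}'\Omega\tilde{\mathbf X}\mid\Pi,\beta,\epsilon_r]=(\operatorname{tr}\Omega/p)\,\mathrm{Id}$, and $\mathbb E|\operatorname{tr}\Omega-bI_0|=o(b)$. The two multiples of $I_0$ in (3) cancel, leaving
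$$\mathbb E\|\nabla^2\log W_r+\kappa_r\mathrm{Id}\|_*\le C\sqrt\delta\,b+o(b).\tag{10}$$
This bound remains valid until block $r$ adds another entry.

At a given stage, $L$ is the product of the full likelihood of the group and the factors $W_r$ outside it. Every outside block is unread or has an annotation as its latest entry. Therefore the expansion in the proposition holds with
$$\Delta=\sum_{r\text{ outside}}(\nabla^2\log W_r+\kappa_r\mathrm{Id})-\mathbf X'\operatorname{diag}(\omega-\psi'(\epsilon))\mathbf X,$$
and (10) gives $\mathbb E\|\Delta\|_*\le C\sqrt\delta\,p+o(p)$.

For the diagonal entries, conditional independence of the blocks gives
$$\sum_{r\text{ outside}}(\nabla^2\log W_r)_{jj}
=\operatorname{Var}\Big(\sum_iX_{ij}\psi_i^+\,\Big|\,\Pi^-,\beta\Big)-\mathbb E\Big[\sum_i\omega_iX_{ij}^2\,\Big|\,\Pi^-,\beta\Big],$$
where the sums are over outside samples. The first sum has a bounded sixth moment and the second a bounded third moment. Since $|\phi|\le|\psi|+1$, Jensen's inequality bounds all fixed moments of $\bar\phi_i$, $\bar\kappa$ and $\hat\gamma$. Hence $\mathbb E|\Delta_{jj}|^3\le C$.

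To finish, choose $\delta=\delta_K\le1/K$ with $C\sqrt{\delta_K}\le K^{-4}/2$, and let $K\to\infty$ slowly enough with $p$. The last assertion of the proposition follows from (8). ∎

### A.3. Proof of Proposition 4.2

The following lemma is used twice.

**Lemma A.2.** *Let $g$ be a positive $C^1$ density. Let $B,H$ be real random variables, let $A_0,A_1$ be random vectors, and let $\lambda=\lambda(A_0)\ge0$. Suppose that $B\sim g$ is independent of $A_0$, and that*
$$\mathbb E\big[\partial_1\chi+\chi\cdot\{(\log g)'(B)+H-\lambda B\}\big]=0\tag{11}$$
*for every $\chi=\chi(B,H,A_0,A_1)$ in $C_c^1$. Then:*

*(a) given $(H,A_0,A_1)$, the density of $B$ is proportional to $g(x)e^{Hx-\lambda x^2/2}$;*

*(b) given $(B,A_0)$, we have $H\sim N(\lambda B,\lambda)$.*

*Proof.* Take product test functions from a countable dense family. Equation (11) then says that, almost surely, the conditional law of $B$ divided by $g(x)e^{Hx-\lambda x^2/2}$ has zero distributional derivative. This proves (a).

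Given $A_0$, the joint law of $(B,H)$ is therefore $g(x)e^{hx-\lambda x^2/2}\,dx\,\nu(dh)$ for some measure $\nu$. Its first marginal is $g$, so $\int e^{hx}\nu(dh)=e^{\lambda x^2/2}$ for almost every $x$. Uniqueness of Laplace transforms gives $\nu=N(0,\lambda)$, which proves (b). ∎

It suffices to prove Propositions 4.2 and 4.3 along arbitrary sequences of stages, passing to subsequences as needed. Given $\mathcal F$, we regard $h$ and $\epsilon=Y-\mathbf X\beta$ as functions of $\beta$. Integration by parts under the posterior gives
$$\mathbb E\sum_j\big[\partial_jw_j+w_j\{(\log\pi)'(\beta_j)+h_j-\hat\gamma\beta_j\}\big]=0.\tag{12}$$
In each use below, $w_j$ is $C^1$ in $\beta$ and vanishes for large $|\beta_j|$, and all terms are integrable. By Proposition 4.1, the Jacobian of $h$ satisfies
$$J=\Delta-\mathbf X'\operatorname{diag}(\psi'(\epsilon))\mathbf X,\qquad \mathbb E\|J\|_*=o(p).\tag{13}$$

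We may assume that $\hat\beta$ has bounded risk. First let $g\in C_c^\infty$, and put $V=p^{-1}\sum_jg(\beta_j,h_j,\hat\gamma)$. By (3), $\nabla\log L$ is a conditional expectation of $\sum_iX_i\psi_i^+$, so its mean square is $O(p)$. For a uniform random index $\iota$, the vector $(\beta_\iota,h_\iota,\hat\gamma,V,\hat\beta_\iota)$ is therefore tight. Let $(B,H,\Gamma,V_\infty,A_1)$ be a subsequential limit, and put $A_0=(\Gamma,V_\infty)$. The empirical law of the $\beta_j$ converges to $\pi$, so $B\sim\pi$ is independent of $A_0$.

Apply (12) with $w_j=\chi(\beta_j,h_j,\hat\gamma,V,\hat\beta_j)$ and divide by $p$. Differentiation through $h_j$ contributes at most $C\,\mathbb E\|J\|_*/p=o(1)$. Differentiation through $V$ contributes at most $C(1+\mathbb E\|J\|)/p=o(1)$. The limit thus satisfies (11), with density $\pi$ and $\lambda=\Gamma$.

By the definition of $V$, we have $V_\infty=\mathbb E[g(B,H,\Gamma)\mid A_0]$. This equals $\bar g(\Gamma)$ by Lemma A.2(b). Tightness extends the conclusion to bounded continuous $g$.

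Finally, Lemma A.2 gives $\mathbb E(A_1-B)^2\ge\mathbb E\operatorname{mmse}(\Gamma)$. The risk bound follows from Fatou's lemma. ∎

### A.4. Proof of Proposition 4.3

Pass to a subsequence along which $(\hat\gamma,\bar\kappa)$ converges in law to $A_0=(\Gamma,\kappa_\infty)$. By uniform integrability, it suffices to show that $\kappa_\infty\le\Phi(\Gamma)$ almost surely.

*Step 1: a test function.* For $u\in C_c^\infty(\mathbb R^2)$, define
$$\theta(x,h,\gamma)=-\partial_xu(x,h)-u(x,h)\{(\log\pi)'(x)+h-\gamma x\}.$$
Evaluate these functions at $(B,H)$ with $H=\gamma B+\sqrt\gamma Z$. Integration by parts given $H$ shows that
$$v_1:=\mathbb Eu=\mathbb E[B\theta],\qquad v_2:=\mathbb E[u\,\partial_x\theta]=\mathbb E\theta^2,\qquad \mathbb E\,\partial_h\theta=-v_1.\tag{14}$$

A square-integrable function of $(B,H)$ that is orthogonal to all such $\theta$ has zero derivative in $x$, and so depends only on $H$. The functions $\theta$ are therefore dense among functions with conditional mean zero given $H$. Approximating $B-\mathbb E[B\mid H]$ gives $\sup_uv_1^2/v_2=\operatorname{mmse}(\gamma)$.

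For fixed $u$, both $v_1$ and $v_2$ are continuous in $\gamma$. Given $\gamma_*\ge0$ and $\delta>0$, we can thus fix $u$ and a bounded, relatively open neighborhood $\mathcal U$ of $\gamma_*$ in $[0,\infty)$ on whose closure
$$v_1>0,\qquad I(v_1^2/v_2)\le\Phi(\gamma)+\delta.\tag{15}$$
Below, $v_1$ and $v_2$ are evaluated at $\hat\gamma$. The symbols $u$, $\theta$ and their partial derivatives denote the vectors of their values at $(\beta_j,h_j,\hat\gamma)$.

*Step 2: a property of the design.* With probability tending to one,
$$\|\mathbf X\|\le3,\qquad \sup_{d\in[-1,1]^p}\|\mathbf X\operatorname{diag}(d)\mathbf X'-\bar d\,\mathrm{Id}\|_F^2\le Cn_0/K,\tag{16}$$
where $\bar d$ is the average of the entries of $d$. Indeed, for fixed $d$ the squared norm has mean at most $n_0(n_0+1)/p$. The norm is $6$-Lipschitz in Frobenius distance on $\{\|\mathbf X\|\le3\}$. Gaussian concentration for a Lipschitz extension bounds the probability of a deviation $t$ above its median by $e^{-cpt^2}$. By convexity in $d$, a union bound over the $2^p$ vertices, with $t$ a large constant, proves (16).

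We work on the $\mathcal F$-measurable event on which (16) holds and $\hat\gamma\in\mathcal U$. Its indicator is implicit in Steps 3 and 4. Write $a_i\approx a_i^*$ if $n_0^{-1}\sum_i\mathbb E|a_i-a_i^*|\to0$, where $i$ ranges over the group.

*Step 3: directional derivatives.* Let $\mathcal D_i$ denote differentiation in $\beta$ along $\operatorname{diag}(u)X_i$. Then
$$\begin{aligned}
\mathcal D_i\epsilon_i&=-X_i'\operatorname{diag}(u)X_i,\\
\mathcal D_i(X_i'\theta)&=X_i'\operatorname{diag}(u\,\partial_x\theta)X_i+X_i'\operatorname{diag}(\partial_h\theta)\,J\operatorname{diag}(u)X_i.
\end{aligned}$$
Substitute (13). The terms involving $\Delta$ have absolute sum at most $C\|\Delta\|_*$, whose mean is $o(n_0)$. The other part of $J$ contributes the $i$th diagonal entry of
$$-\{\mathbf X\operatorname{diag}(\partial_h\theta)\mathbf X'\}\operatorname{diag}(\psi'(\epsilon))\{\mathbf X\operatorname{diag}(u)\mathbf X'\}.$$
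By (16), Proposition 4.2 and (14),
$$\mathcal D_i\epsilon_i\approx-v_1,\qquad \mathcal D_i(X_i'\theta)\approx v_2+v_1^2\psi'(\epsilon_i).\tag{17}$$
Put $\lambda=v_2/v_1^2$ and
$$H_i=\lambda\epsilon_i+\psi(\epsilon_i)+X_i'\theta/v_1,$$
with $H_i=0$ outside our event. Then (17) gives $\mathcal D_iH_i\approx0$.

*Step 4: integration by parts.* For a bounded $C^1$ function $\chi_i$ of $\beta$, apply (12) with $w=\chi_i\operatorname{diag}(u)X_i$. By the definition of $\theta$,
$$\mathbb E\big[\mathcal D_i\chi_i-\chi_iX_i'\theta+\chi_iX_i'd\big]=0,\qquad d_j=(\partial_hu)_jJ_{jj}.\tag{18}$$
The term containing $d$ is negligible. Proposition 4.1 and the Cauchy–Schwarz inequality give
$$\sum_j\mathbb E\Delta_{jj}^2\le\Big(\sum_j\mathbb E|\Delta_{jj}|\Big)^{1/2}\Big(\sum_j\mathbb E|\Delta_{jj}|^3\Big)^{1/2}\le Cp/K^2.$$
The other part of $J_{jj}$ is bounded by a constant times the squared length of column $j$ of $\mathbf X$, so its mean square is $O(K^{-2})$. Hence $n_0^{-1}\mathbb E\|\mathbf Xd\|^2=O(1/K)$.

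First take $\chi_i=X_i'\theta$ in (18). With (17), this gives $n_0^{-1}\sum_i\mathbb E(X_i'\theta)^2\le C$. Thus $H_\iota$ is tight for a uniform index $\iota$.

Next take $\chi_i=\chi(\epsilon_i,H_i,\hat\gamma,\bar\kappa,\bar\phi_i)$, where $\chi\in C_c^1$ vanishes unless its third argument lies in $\mathcal U$. The last three arguments are $\mathcal F$-measurable, so Step 3 gives $\mathcal D_i\chi_i\approx-v_1\partial_1\chi$. Moreover,
$$X_i'\theta=v_1\{(\log f)'(\epsilon_i)+H_i-\lambda\epsilon_i\}.$$
Let $(\epsilon_\infty,H,A_0,A_1)$ be a subsequential limit of $(\epsilon_\iota,H_\iota,(\hat\gamma,\bar\kappa),\bar\phi_\iota)$. The empirical law of the errors converges to $f$, so $\epsilon_\infty\sim f$ is independent of $A_0$. Absorbing the factor $v_1$ into $\chi$, equation (18) shows that the limit satisfies (11) with density $f$, conditionally on $\Gamma\in\mathcal U$.

*Step 5: conclusion.* Put $v=1/\lambda$. On $\{\Gamma\in\mathcal U\}$, Lemma A.2 shows that
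$$\mathbb E[\psi(\epsilon_\infty)\mid H,A_0,A_1]=\psi_v(vH),$$
and that $vH$ has density $f*N(0,v)$ given $A_0$.

By definition, $\bar\kappa=n_0^{-1}\sum_i\bar\phi_i^2$. By Proposition 4.1, also $n_0^{-1}\sum_i\bar\phi_i\psi(\epsilon_i)-\bar\kappa\to0$ in $L^1$. The bounded moments allow passage to the limit, so $\mathbb E[A_1^2\mid A_0]=\kappa_\infty$ and
$$\kappa_\infty=\mathbb E[A_1\psi(\epsilon_\infty)\mid A_0]=\mathbb E[A_1\psi_v(vH)\mid A_0]\le\sqrt{\kappa_\infty I(v)}.$$
By (15), $\kappa_\infty\le\Phi(\Gamma)+\delta$ on $\{\Gamma\in\mathcal U\}$. Cover $[0,\infty)$ by countably many such neighborhoods and let $\delta\downarrow0$. ∎

### A.5. Proof of the lower bounds in Theorems 4.4 and 4.5

Conditioning on the random seed reduces the problem to deterministic procedures.

In the sequential case, number the stages $k=0,\dots,qK-1$. The latest annotations outside the current group come from the preceding $K-1$ stages. Hence
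$$\hat\gamma_k\le\frac{n_0}p\sum_{l=(k-K+1)_+}^{k-1}\bar\kappa_l.$$
Since $\Phi(\gamma(\cdot))$ is increasing, (2) gives
$$\frac\alpha K\sum_{l=(k-K+1)_+}^{k-1}\Phi(\gamma(l/K))\le\gamma(k/K).$$
Put $e_k=\mathbb E\{\hat\gamma_k-\gamma(k/K)\}_+$. The function $\Phi$ is increasing, bounded and locally Lipschitz, so Proposition 4.3 yields
$$e_k\le\frac CK\sum_{l<k}e_l+o(1),$$
uniformly in $k$. Gronwall's inequality gives $\max_ke_k\to0$. The output is measurable with respect to the $\sigma$-field $\mathcal F$ of the last stage. By Proposition 4.2, its risk is at least $\operatorname{mmse}(\gamma(q))-o(1)$.

In the parallel case, let $\Gamma_t$ be the sum of the $\kappa_r$ posted in round $t$, with $\Gamma_0=0$. Every stage of round $t+1$ has $\hat\gamma\le\Gamma_t$. Summing Proposition 4.3 over the $K$ groups gives
$$\mathbb E\{\Gamma_{t+1}-\alpha\Phi(\Gamma_t)\}_+\to0.$$
By induction, $\mathbb E(\Gamma_q-\gamma_q)_+\to0$. Add an empty round $q+1$ and apply Proposition 4.2 at one of its stages. ∎

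## Appendix B. Analysis of Algorithm 1

We use the state evolution theorem for AMP (Bayati and Montanari, 2011; Javanmard and Montanari, 2013), in its form with memory (Celentano, Montanari and Wu, 2020). Here $\mathbf X$ is the full design.

**State evolution.** *Assume (C1), with finite second moments. Let the rows carry labels $g_i\in\{1,\dots,K\}$ with limiting frequencies $1/K$. For Lipschitz $C^1$ functions $\eta^t$ and $F_t$, start from $h^0=0$, $\xi^0=0$ and iterate*
$$\begin{aligned}
m^t&=\eta^t(h^t),& z^t&=\mathbf Xm^t-a_t\xi^t,\\
\xi_i^{t+1}&=F_t(z_i^0,\dots,z_i^t,Y_i;g_i),& h^{t+1}&=\mathbf X'\xi^{t+1}-\textstyle\sum_{s\le t}d_{ts}m^s.
\end{aligned}$$
*Define scalar variables recursively, with $B\sim\pi$, $H^0=0$ and $M^t=\eta^t(H^t)$:*

- *The vector $(Z^*,Z^0,\dots,Z^t)$ is centered Gaussian, with the same second moments as $(B,M^0,\dots,M^t)$.*
- *$\Xi^{t+1}=F_t(Z^0,\dots,Z^t,Z^*+\epsilon;g)$, where $\epsilon\sim f$ and the uniform label $g$ are independent of each other and of this vector.*
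- *$H^{t+1}=\alpha\,\mathbb E[\partial_YF_t]\,B+W^{t+1}$, where $(W^t)$ is a centered Gaussian sequence independent of $B$, with $\mathbb EW^sW^t=\alpha\,\mathbb E\,\Xi^s\Xi^t$.*

*If $a_t=\mathbb E(\eta^t)'(H^t)$ and $d_{ts}=\alpha\,\mathbb E\,\partial_{z^s}F_t$, then $p^{-1}\|m^t-\beta\|^2\to\mathbb E(M^t-B)^2$ in probability for each fixed $t$.*

Fix $K$. Define $\gamma^K_0=0$ and
$$\gamma^K_{t+1}=\frac\alpha K\sum_{s=(t-K+1)_+}^{t}\Phi(\gamma^K_s),\qquad v_t=\operatorname{mmse}(\gamma_t^K).\tag{19}$$
Take $\eta^t=\eta_{\gamma_t^K}$. Take $F_t(\cdot\,;g)=\psi_{v_s}(Y-z^s)$, where $s\le t$ is the latest step at which group $g$ was read, and take $F_t=0$ if it has not been read.

These functions are Lipschitz. By (C2), the relevant posterior densities are proportional to $\exp\{-\lambda(x-x_0)^2/2+k(x)\}$, with $\lambda>0$ and $k'$ bounded. Integration by parts gives
$$\lambda\,\mathbb E(x-x_0)^2\le1+\|k'\|_\infty\,\mathbb E|x-x_0|,$$
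so their variances are bounded uniformly in $x_0$. The derivatives of $\eta_\gamma$ and $\psi_v$ are affine functions of these variances.

Suppose inductively that $H^s\mid B\sim N(\gamma_s^KB,\gamma_s^K)$ for $s\le t$. Then $a_s=v_s$, and $Z^*+\epsilon-Z^s$ has density $f*N(0,v_s)$. Under this density, $\mathbb E\psi_{v_s}'=\mathbb E\psi_{v_s}^2=I(v_s)$. It follows that $d_{ts}=-\alpha I(v_s)/K$ for the $K$ most recent steps, and that $d_{ts}=0$ otherwise. It also follows that $H^{t+1}\mid B\sim N(\gamma_{t+1}^KB,\gamma_{t+1}^K)$.

The iteration is therefore Algorithm 1, and its normalized squared error converges in probability to $\operatorname{mmse}(\gamma^K_{qK})$. Projecting the output onto a ball of radius $C\sqrt p$, with $C^2>\mathbb EB^2$, gives convergence in expectation.

For fixed $K$ and $q$, the stored numbers are polynomially bounded with probability tending to one. On the event $\|\mathbf X\|\le C$, every step is Lipschitz with a bounded constant. Rounding to precision $p^{-3}$ thus leaves the limit unchanged. The sequential implementation uses $O(Kp\log p)$ bits. For $K=1$, each machine sends $O(p\log p)$ bits per round.

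For $K=1$, (19) is the recursion of Theorem 4.5. As $K\to\infty$, it is a Riemann sum approximation of (2), and Gronwall's inequality gives $\gamma^K_{qK}\to\gamma(q)$. Letting $K$ grow slowly enough completes the proofs of Theorems 4.4 and 4.5. ∎
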